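\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathsf E}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\alp}{\alpha}
\newcommand{\bet}{\beta}
\newcommand{\gam}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lam}{\Lambda}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\title{Small doubling in compact semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
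We show that compact sets $A$ and $B$ of positive measure in a compact
connected semisimple group satisfy either $\mu(AB)=1$, or
$$ \mu(AB)\ge\mu(A)+\mu(B)+\sqrt{\mu(A)\mu(B)(1-\mu(AB))}. $$
The strong Breuillard--Green conjecture, in its two-set form, predicts this
inequality with the square root multiplied by $2$. We do not reach this
coefficient, but we obtain the conjectured order of magnitude uniformly, for
sets of all measures. As a consequence, the constant in the measure growth
theorem of Jing and Tran is raised from about $10^{-12}$ to $1$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $G$ be a compact connected group with the Haar probability measure $\mu$.
By a classical theorem of Kemperman~\cite{k}, the product set
$AB:=\{ab\colon a\in A,\ b\in B\}$ of two nonempty compact sets
$A,B\subseteq G$ has measure at least $\min\{1,\mu(A)+\mu(B)\}$. Arcs of the
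circle attain this bound, and so do their inverse images under characters.
A better bound can therefore be expected only if $G$ is \emph{semisimple};
that is, has no nontrivial continuous homomorphism to the circle. We prove
the following estimate.

\begin{theorem}\label{t:main}
Let $G$ be a compact connected semisimple group. If $A,B\subseteq G$ are
compact sets of positive measure with $\mu(AB)<1$, then
$$ \mu(AB)\ge\mu(A)+\mu(B)+\sqrt{\mu(A)\mu(B)(1-\mu(AB))}. $$
\end{theorem}

The last term is optimal up to a factor of $2$, whatever the measures of $A$
and $B$ are. To see this, let $T_\theta\subseteq\SO(3)$ be the set of all
rotations moving a fixed unit vector by an angle of at most $2\theta$. Then
$\mu(T_\theta)=\sin^2\theta$, and $T_\theta T_{\theta'}=T_{\theta+\theta'}$
for $\theta+\theta'<\pi/2$, while
$$ \sin^2(\theta+\theta')=\sin^2\theta+\sin^2\theta'
                         +2\sin\theta\sin\theta'\cos(\theta+\theta'). $$
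These sets are believed to be extremal.

\begin{conjecture}\label{j:BG}
Theorem~\ref{t:main} remains true with the square root multiplied by $2$.
\end{conjecture}

For $G=\SO(3)$ and $A=B$, this is the inequality
$\mu(A^2)\ge4\mu(A)(1-\mu(A))$, known as the strong Breuillard--Green
conjecture; see~\cite{jtz}. We do not prove Conjecture~\ref{j:BG}. To our
knowledge, the best earlier result in its direction for sets of arbitrary
measure is the following one.

\begin{theorem}[Jing and Tran \cite{jt}]\label{t:JT}
There is an absolute constant $c>0$ such that every compact subset $A$ of a
compact connected semisimple Lie group with $\mu(A)\le\frac12$ satisfies
$$ \mu(A^2)\ge2\mu(A)+c\,\mu(A)(1-2\mu(A)). $$
\end{theorem}

The constant obtained in~\cite{jt} is about $10^{-12}$, and the conjectured
value is $2$. Theorem~\ref{t:main} gives $c=1$. Indeed, writing
$\alp:=\mu(A)$, from $\mu(A^2)<2\alp+\alp(1-2\alp)$ we would get
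$1-\mu(A^2)>(1-2\alp)^2$, and Theorem~\ref{t:main} would then yield the
opposite inequality.

More is known about small sets. Jing, Tran, and Zhang~\cite{jtz} have shown
that $\mu(A^2)\ge(4-\eps)\mu(A)$ if $\mu(A)$ is small enough. Machado~\cite{m1}
has found the asymptotically sharp Brunn--Minkowski inequality for two small
subsets of any compact connected Lie group, and has studied its stability
in~\cite{m2}. These results are stronger than ours where they apply, which is
below an unspecified threshold. They do not cover sets of moderate measure,
nor the product of a small set and a large one.

It is convenient to treat $A$, $B$, and the inverse of the complement of $AB$
on an equal footing. We say that a triple $(A,B,C)$ of measurable sets of
positive measure is \emph{void} if $1\notin ABC$; this property is preserved
by cyclic permutations. Theorem~\ref{t:main} follows from the first assertion
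of the next result.

\begin{theorem}\label{t:triple}
Let $(A,B,C)$ be a void triple in a compact connected semisimple group. Denote
the measures of the three sets by $\alp,\bet,\gam$, and let
$\del:=1-\alp-\bet-\gam$. Then
\begin{itemize}
\item[i)] $\del\ge\sqrt{\alp\bet\gam}$;
\item[ii)] if $\gam\ge\frac12$, then $\del\ge\sqrt{\alp\bet}$;
\item[iii)] if $\min\{\alp,\bet,\gam\}\ge\frac16$, then $\del\ge\frac16$.
\end{itemize}
\end{theorem}

The last two assertions have the following immediate consequences.

\begin{corollary}\label{c:main}
Let $G$ be a compact connected semisimple group. Every compact set
$A\subseteq G$ with $\mu(A)\le\frac16$ satisfies $\mu(A^2)\ge3\mu(A)$. Any
measurable sets $A,B,C\subseteq G$, each of measure exceeding $\frac5{18}$,
satisfy $ABC=G$.
\end{corollary}

The complement of $T_{\pi/3}$ is product-free. Thus, the supremum of the
measures of product-free sets in $\SO(3)$, and also in $\SU(2)$, lies between
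$\frac14$ and $\frac5{18}$. Kemperman's theorem gives the upper bound
$\frac13$, and for these two groups the quasirandomness bound of
Gowers~\cite{g} is weaker still.

Our argument needs sets for which the equation $abc=1$ has few solutions,
rather than none, and so we in fact prove a counting result. For measurable
functions $f,g,h\colon G\to[0,1]$, let
$$ \Lam(f,g,h):=\iint f(x)g(y)h((xy)^{-1})\,d\mu(x)\,d\mu(y). $$
Define
$$ \xi(\alp):=\begin{cases}
     (6\alp)^{-1/2}, & 0<\alp\le\frac16,\\
     3(\frac12-\alp), & \frac16\le\alp\le\frac56,\\
     -(6-6\alp)^{-1/2}, & \frac56\le\alp<1,
   \end{cases}\qquad
   \omega(z):=\begin{cases}
     0, & z\ge1,\\ \frac12-\frac z4, & |z|<1,\\ 1, & z\le-1,
   \end{cases} $$
and
$$ W(\alp,\bet):=\int_0^\alp\!\!\int_0^\bet\omega(\xi(s)\xi(t))\,dt\,ds,
                                          \qquad \alp,\bet\in[0,1]. $$

\begin{theorem}\label{t:aux}
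Let $G$ be a compact connected semisimple group, and let $0<\tau\le1$. If the
measurable functions $f,g,h\colon G\to[0,1]$ have the means $\alp\le\tau$,
$\bet\le\tau$, and $1-\tau/2$, respectively, then
$$ \Lam(f,g,h)\ge\tau^2\,W(\alp/\tau,\bet/\tau). $$
\end{theorem}

The proof uses no structure theory of approximate groups. We consider a
counterexample minimizing a suitable functional, and compute the second
variation in the direction of the lengths of the gradients of $f$ and $g$.
Translation invariance turns the result into an inequality involving only the
angle between two independent random gradients. If the gradients span a plane,
then this angle is uniformly distributed. If they span a larger space, then
after a linear change of variables the cosine of the angle has variance at
most $\frac13$. Semisimplicity excludes the remaining case of a line.

Several ingredients come from isoperimetry. Differential inequalities for an
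extremal function were derived from the second variation by Bavard and
Pansu~\cite{bp}, and a matrix version was combined with a maximum principle by
Milman and Neeman~\cite{mn}. Translations were used in the second variation of
a bilinear functional by Heilman and Tarter~\cite{ht}. Our change of variables
is Petty's minimal surface area position~\cite{p}; see also~\cite{gp}.

Notation is collected in Section~\ref{s:not}. In Section~\ref{s:kemp} we
deduce Theorem~\ref{t:triple} from Theorem~\ref{t:aux}. Section~\ref{s:bar}
contains the calculus needed to handle the function $W$. The minimal
counterexample is studied in Section~\ref{s:min}, the planar case is treated
in Section~\ref{s:plane}, and Theorem~\ref{t:aux} is proved in
Section~\ref{s:final}.

\section{Notation}\label{s:not}

\subsection{Groups}
All integrals over $G$ are taken with respect to $\mu$. If
$f,g,h\colon G\to[0,1]$ have the means $\alp,\bet,\gam$, then the convolution
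of $f$ and $g$ is bounded by $\min\{\alp,\bet\}$, whence
\begin{equation}\label{e:triv}
  \Lam(f,g,h)=\alp\bet-\Lam(f,g,1-h)\ge\alp\bet-(1-\gam)\min\{\alp,\bet\}.
\end{equation}
For a closed subgroup $H\le G$, the pair $(f,g)$ is \emph{$H$-invariant} if
$f(xt)=f(x)$ and $g(ty)=g(y)$ for all $t\in H$. For measurable functions these
equalities are understood in $L^2(G)$.

\subsection{Gradients}
If $G$ is a Lie group, we fix an $\Ad$-invariant inner product on its Lie
algebra $\fg$. For a pair $(f,g)$ of smooth functions, we define
$\nabla f,\nabla g\colon G\to\fg$ by
$$ \langle\nabla f(x),X\rangle=\frac d{ds}f(x\exp sX)\Big|_{s=0},\qquad
   \langle\nabla g(y),X\rangle=\frac d{ds}g((\exp sX)y)\Big|_{s=0}. $$
Thus, the first function of a pair is always differentiated on the right, and
the second on the left. We have $\int\nabla f=\int\nabla g=0$. If the pair is
$H$-invariant, then both gradients are orthogonal to the Lie algebra of $H$,
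and
\begin{equation}\label{e:equiv}
  \nabla f(xt)=\Ad(t)^{-1}\nabla f(x),\quad
  \nabla g(ty)=\Ad(t)\nabla g(y),\qquad t\in H.
\end{equation}

\subsection{Angles}\label{ss:angles}
Suppose that $f$ and $g$ are nonconstant, and that their gradients take values
in a subspace $\fm\subseteq\fg$. Any inner product on $\fm$ determines a
probability measure on $G\times G$ with the density proportional to
$|\nabla f(x)||\nabla g(y)|$. We write $\E$ for the expectation with respect
to this measure, and $\zeta(x,y)$ for the cosine of the angle between
$\nabla f(x)$ and $\nabla g(y)$. The variables $x$ and $y$ are independent,
and $\E\zeta=0$ since $\int\nabla f=0$.

\subsection{Barriers}
Let $Z$ be continuous on $[0,1]^2$ and continuously differentiable on
$(0,1)^2$. We say that $(a,p,b)$ is a \emph{jet} of $Z$ at a point
$P\in(0,1)^2$ if, for all $(u,v)$ in a dense subset of $\R^2$,
$$ Z(P+t(u,v))=Z(P)+t\,dZ_P(u,v)+\tfrac12\,t^2(au^2+2puv+bv^2)+o(t^2) $$
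as $t\to0$ from at least one side. Where $Z$ is twice continuously
differentiable, $(Z_{\alp\alp},Z_{\alp\bet},Z_{\bet\bet})$ is a jet.

We call $Z$ a \emph{barrier} if $Z(\alp,\bet)\le\frac12\alp\bet$ everywhere,
and at each point of $(0,1)^2$ a jet with $a,b\ge0$ and $0\le p\le1$ is
specified. For $0<\tau\le1$ we let
$Z_\tau(\alp,\bet):=\tau^2Z(\alp/\tau,\bet/\tau)$. This rescaling preserves
both the jets and the bound $\frac12\alp\bet$.

\section{Kemperman's transform and void triples}\label{s:kemp}

In this section we assume Theorem~\ref{t:aux}. We first locate the zeros of
$W$. Let
$$ \del_0(\alp):=\sqrt{2\alp/3}-\alp. $$
This function increases on $[0,\frac16]$, and $\del_0(\frac16)=\frac16$.

\begin{lemma}\label{l:zero}
If $0<\alp\le\bet\le\frac12$ and $W(\alp,\bet)=0$, then $\alp\le\frac16$ and
$$ \tfrac12-\alp-\bet\ge\del_0(\alp)\ge\sqrt{\alp\bet}. $$
\end{lemma}

\begin{proof}
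We have $\xi(\alp)\xi(\bet)\ge1$, as otherwise the integrand defining $W$
would be positive near $(\alp,\bet)$. Since $\xi$ is decreasing, it follows
that $\xi(\alp)\ge1$; that is, $\alp=y^2/6$ with $0<y\le1$. Also,
$\xi(\bet)\ge y$, so that $\bet\le\frac12-\frac y3$. Therefore
$$ \tfrac12-\alp-\bet\ge\tfrac16\,y(2-y)=\del_0(\alp), $$
while $36\alp\bet\le y^2(3-2y)\le y^2(2-y)^2$.
\end{proof}

\begin{lemma}\label{l:box}
Let $0<\sigma\le\frac16$. If the three measures of a void triple lie in
$[\sigma,\frac12]$, then their sum is at most $1-\del_0(\sigma)$.
\end{lemma}

\begin{proof}
Consider all void triples with the measures
$\alp,\bet,\gam\in[\sigma,\frac12]$, and let $S$ be the supremum of
$\alp+\bet+\gam$ over them. For $0<\eps<\sigma/2$, choose among these triples
one, say $(A,B,C)$, for which the quantity
$$ F:=\alp+\bet+\gam+\eps(\alp^2+\bet^2+\gam^2) $$
falls short of its supremum by less than $\eps^3/2$.

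We claim that at most one of the three measures lies in
$[\sigma+\eps,\frac12-\eps]$. If not, then by the cyclic symmetry we can
assume that both $\alp$ and $\bet$ lie in this interval. For $z\in G$, let
$u:=\mu(Az\setminus A)$ and $v:=\mu(z^{-1}B\setminus B)$. These are continuous
functions of $z$ vanishing at the identity, and the average value of $u$ is
$\alp(1-\alp)>\eps$. Since $G$ is connected, we can find $z$ with $u+v=\eps$.
Following Kemperman~\cite{k}, we form the void triples
$$ (A\cup Az,\ B\cap z^{-1}B,\ C)\quad\text{and}\quad
   (A\cap Az,\ B\cup z^{-1}B,\ C). $$
Their measures $(\alp\pm u,\bet\mp v,\gam)$ stay in $[\sigma,\frac12]$. The
average of their values of $F$ exceeds the original value by
$\eps(u^2+v^2)\ge\eps^3/2$, which is impossible.

Letting $\eps\to0$ along a suitable sequence, we obtain a limit point
$(\alp',\bet',\gam')\in[\sigma,\frac12]^3$ with the sum of the coordinates
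equal to $S$, and with at least two coordinates in $\{\sigma,\frac12\}$. If
two coordinates are equal to $\sigma$, then
$S\le\frac56\le1-\del_0(\sigma)$.

Otherwise, we can assume that $\gam'=\frac12$. For each of the approximating
triples, increase $1_C$ to a function $h\colon G\to[0,1]$ of mean $\frac12$.
By Theorem~\ref{t:aux} with $\tau=1$,
$$ 0\le W(\alp,\bet)\le\Lam(1_A,1_B,h)\le\tfrac12-\gam. $$
In the limit, $W(\alp',\bet')=0$. Since $W$ is symmetric, Lemma~\ref{l:zero}
gives $1-S\ge\del_0(\min\{\alp',\bet'\})\ge\del_0(\sigma)$.
\end{proof}

\begin{proof}[Deduction of Theorem~\ref{t:triple} from Theorem~\ref{t:aux}]
We have $\Lam(1_A,1_B,1_C)=0$, and then $\alp,\bet\le1-\gam$
by~\eqref{e:triv}. If $\gam\ge\frac12$, then Theorem~\ref{t:aux} with
$\tau:=2(1-\gam)$ shows that $W(\alp/\tau,\bet/\tau)=0$. By
Lemma~\ref{l:zero},
$$ \frac\del\tau=\frac12-\frac\alp\tau-\frac\bet\tau
                                       \ge\frac{\sqrt{\alp\bet}}\tau. $$
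This proves ii). By the cyclic symmetry, it also proves i) and iii) in the
case where one of the three measures is at least $\frac12$.

Suppose now that all three measures are smaller than $\frac12$, and that
$\alp$ is the smallest of them. If $\alp\ge\frac16$, then Lemma~\ref{l:box}
gives $\del\ge\frac16$, which is iii); moreover,
$\sqrt{\alp\bet\gam}\le(5/18)^{3/2}<\frac16\le\del$. If $\alp<\frac16$, then
the lemma gives $\del\ge\del_0(\alp)$, so that $\bet+\gam\le1-\sqrt{2\alp/3}$
and
$$ \sqrt{\alp\bet\gam}\le\sqrt\alp\,\Big(\frac12-\sqrt{\frac\alp6}\Big)
   \le\sqrt\alp\,\Big(\sqrt{\frac23}-\sqrt\alp\Big)=\del_0(\alp)\le\del. $$
Here the middle inequality compares two linear functions of $\sqrt\alp$, and
it holds at both $\alp=0$ and $\alp=\frac16$.
\end{proof}

\section{Two barriers}\label{s:bar}

The function $\xi$ is continuously differentiable, with $\xi'=-3/\nu(\xi)$,
where $\nu(\theta):=\min\{1,|\theta|^{-3}\}$. Since $\xi(1-\alp)=-\xi(\alp)$
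and $\omega(z)+\omega(-z)=1$, the function $\frac12\alp\bet-W(\alp,\bet)$ is
invariant under each of the substitutions
\begin{equation}\label{e:sym}
  \alp\mapsto1-\alp,\qquad\bet\mapsto1-\bet,\qquad\alp\leftrightarrow\bet.
\end{equation}
It is nonnegative on $[0,\frac12]^2$, and therefore on the whole square. In
the rest of this section we abbreviate $\xi:=\xi(\alp)$, $\eta:=\xi(\bet)$,
and $z:=\xi\eta$.

\begin{lemma}\label{l:W}
The function $W$ is a barrier, with the jets satisfying
$ab\ge\frac13\,p(1-p)$.
\end{lemma}

\begin{proof}
The derivative $W_\alp=\int_0^\bet\omega(\xi(\alp)\xi(t))\,dt$ is continuous
on the open square by dominated convergence, and so is $W_\bet$.

The set $|z|\ge1$ has four components. On the one contained in
$[0,\frac12]^2$ we have $W=0$. By~\eqref{e:sym}, on each of them $W$ is the
sum of an affine function and $p\alp\bet$, where $p\in\{0,1\}$. The
differential of $z$ does not vanish on the curves $|z|=1$. Consequently,
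$(0,p,0)$ is a jet at every point with $|z|\ge1$, including the points of
these curves.

Suppose now that $|z|<1$. For $\xi>0$ we have
$$ W_\alp=\frac13\int_\eta^{1/\xi}
                \Big(\frac12-\frac{\xi\theta}4\Big)\nu(\theta)\,d\theta, $$
whence
$$ 4W_{\alp\alp}=\frac1{\nu(\xi)}\Big(\frac{\nu(1/\xi)}{\xi^2}
                      +\int_\eta^{1/\xi}\theta\nu(\theta)\,d\theta\Big). $$
Evaluating the integral and using~\eqref{e:sym}, we get
\begin{equation}\label{e:hess}
  4W_{\alp\alp}=\begin{cases}
     \frac12(3-\eta^2) &\text{if}\ |\xi|,|\eta|\le1,\\
     \frac12|\xi|(3-z^2) &\text{if}\ |\xi|\ge1,\\
     1/|\eta| &\text{if}\ |\eta|\ge1.
  \end{cases}
\end{equation}
These formulas extend to $\xi=0$ by continuity, and those for $W_{\bet\bet}$
are obtained by switching $\xi$ and $\eta$. Thus, $W$ is twice continuously
differentiable in the region $|z|<1$, with $p=W_{\alp\bet}=\frac12-\frac z4$.
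In view of
$$ \tfrac14(3-\xi^2)(3-\eta^2)=\tfrac12(3-z^2)+\tfrac34(1-\xi^2)(1-\eta^2), $$
in all three cases we have
\[ 16W_{\alp\alp}W_{\bet\bet}\ge\frac{3-z^2}2\ge\frac{4-z^2}3
                                      =\frac{16}3\,p(1-p). \qedhere \]
\end{proof}

Our second barrier comes from spherical geometry. Write $X:=1-2\alp$,
$Y:=1-2\bet$, and $R:=\sqrt{\max\{1-X^2-Y^2,0\}}$. On the open square, let
$$ p_0(\alp,\bet):=\frac1\pi\arccos\frac{XY}{\sqrt{(1-X^2)(1-Y^2)}} $$
if $R>0$; if $R=0$, let $p_0:=0$ for $XY>0$, and $p_0:=1$ for $XY<0$. This
function is continuous, and we define
$$ V(\alp,\bet):=\int_0^\alp\!\!\int_0^\bet p_0(s,t)\,dt\,ds. $$

\begin{lemma}\label{l:V}
The function $V$ is a barrier, with the jets satisfying
$\sqrt{ab}=\pi^{-1}\sin\pi p$.
\end{lemma}

\begin{proof}
As above, $\frac12\alp\bet-V$ is invariant under~\eqref{e:sym} and
nonnegative. For $R>0$ we have
$$ \frac{\partial p_0}{\partial X}=-\frac Y{\pi(1-X^2)R}
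           =\frac\partial{\partial Y}\,\frac R{\pi(1-X^2)}. $$
The singularity at $R=0$ is integrable, and integration gives
\begin{equation}\label{e:V}
  V_{\alp\alp}=\frac R{\pi(1-X^2)},\qquad V_{\alp\bet}=p_0,\qquad
  V_{\bet\bet}=\frac R{\pi(1-Y^2)}.
\end{equation}
These derivatives are continuous on the open square. It remains to notice that
$\sin\pi p_0=R/\sqrt{(1-X^2)(1-Y^2)}$.
\end{proof}

\begin{lemma}\label{l:WV}
We have $W\le V$.
\end{lemma}

\begin{proof}
The difference $V-W$ vanishes on the boundary of the square and is invariant
under~\eqref{e:sym}. If the assertion is wrong, then $V-W$ attains a negative
minimum at a point with $0<\alp\le\bet\le\frac12$. At this point $W>0$, and
therefore $0\le z<1$. Let $X_*:=3\pi^2/16-1=0.850\ldots$

\medskip\noindent{\bf Case 1: $X\ge X_*$.}
It suffices to show that $V_\alp\ge W_\alp$ throughout the region $X\ge X_*$,
$Y\ge0$, since integrating from $\alp=0$ then gives $V\ge W$ there.

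Fix $X\in[X_*,1)$, and consider $p_0$ and $p:=\omega(z)$ as functions of
$Y\in[0,1)$. Let $r:=\sqrt{1-X^2}$ and $Y_0:=2\sqrt{(1-X)/3}$, so that
$Y_0<r$. We have $p=\frac12-Y/(4Y_0)$ for $Y<Y_0$, and $p=0$ otherwise. Define
$q:=\pi^{-1}\arccos(Y/r)$ for $Y\le r$, and $q:=0$ otherwise. Since $Y\le r$
implies $X^2\le1-Y^2$, we have $p_0\ge q$.

From $2\pi^2<64/3$ we get $\pi r<4Y_0$. Hence,
$q\le\frac12-Y/(\pi r)\le p$ on $[0,Y_0)$, while $q\ge0=p$ on $[Y_0,1)$.
Furthermore,
$$ \int_0^1(q-p)\,dY=\frac r\pi-\frac38\,Y_0\ge0, $$
the inequality being equivalent to $X\ge X_*$. It follows that the integral of
$q-p$ over $[Y,1]$ is nonnegative for every $Y\in[0,1]$. The same is then true
for the integral of $p_0-p$, which is $2(V_\alp-W_\alp)$.

\medskip\noindent{\bf Case 2: $X<X_*$.}
We show that $W_{\bet\bet}>V_{\bet\bet}$, which is impossible at a minimum.
By~\eqref{e:hess},
$$ W_{\bet\bet}=\begin{cases}
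     \frac3{32}(4-3X^2) &\text{if}\ X\le\frac23,\\
     \frac14\sqrt{3(1-X)} &\text{if}\ X\ge\frac23.
   \end{cases} $$
By~\eqref{e:V}, we have $\pi V_{\bet\bet}=N^{-1}\sqrt{\max\{N-X^2,0\}}$, where
$N:=1-Y^2$ lies in $[1-X^2,1]$. As a function of $N$, this expression is
nondecreasing for $N\le2X^2$, and decreasing for $N\ge2X^2$.

If $X^2\ge\frac12$, then $\pi V_{\bet\bet}\le\sqrt{1-X^2}<\pi W_{\bet\bet}$,
the last inequality being equivalent to $X<X_*$.

If $\frac13\le X^2\le\frac12$, we use the bound $\pi V_{\bet\bet}\le1/(2X)$.
The function $2\pi XW_{\bet\bet}$ increases up to $X=\frac23$ and then
decreases. Its values at $X^2=\frac13$ and $X^2=\frac12$ are $1.02\ldots$ and
$1.04\ldots$, respectively; hence, it exceeds $1$.

Finally, if $t:=X^2\le\frac13$, then
\begin{align*}
  (1-t)\pi V_{\bet\bet}&\le\sqrt{1-2t}\le\frac{13}{12}-\frac32\,t\\
     &<0.294\,(4-3t)(1-t)<(1-t)\pi W_{\bet\bet}.
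\end{align*}
For the second inequality, notice that the squares of the two sides differ by
$(\frac5{12}-\frac32t)^2$. The third follows from the fact that
$0.882t^2-0.558t+0.092$ has a negative discriminant, and the fourth from
$3\pi/32>0.294$.
\end{proof}

\section{The minimal counterexample}\label{s:min}

In this section and the next one, $G$ is a compact connected semisimple Lie
group, $0<\tau\le1$, and $h\colon G\to[0,1]$ is a fixed smooth function of
mean $1-\tau/2$. A pair $(f,g)$ of measurable functions $G\to[0,1]$ with the
means $\alp,\bet\le\tau$ is said to \emph{violate} a barrier $Z$ if
$$ \Lam(f,g,h)<Z_\tau(\alp,\bet). $$

\begin{lemma}\label{l:inner}
If $(f,g)$ violates a barrier, then $0<\alp,\bet<\tau$, and neither $f$ nor
$g$ is constant.
\end{lemma}

\begin{proof}
We have $\Lam(f,g,h)<\frac12\alp\bet$, and in particular $\alp,\bet>0$. If
$\max\{\alp,\bet\}=\tau$, this contradicts~\eqref{e:triv}. If $f$ or $g$ is
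constant, then $\Lam(f,g,h)=(1-\tau/2)\alp\bet\ge\frac12\alp\bet$, a
contradiction again.
\end{proof}

\begin{proposition}\label{p:min}
Let $H\le G$ be a closed subgroup, and suppose that a barrier $Z$ is violated
by an $H$-invariant pair. Then $Z$ is violated by a smooth $H$-invariant pair
$(f,g)$ with the following properties, where $(a,p,b)$ denotes the jet of
$Z_\tau$ at the point $(\int f,\int g)$:
\begin{itemize}
\item[i)] the values of $\nabla f$ and the values of $\nabla g$ span the same
  nonzero subspace $\fm\subseteq\fg$;
\item[ii)] for every $\Ad(H)$-invariant inner product on $\fm$, there is a
  function $\kappa\colon G\times G\to[0,1]$ such that, in the notation of
  Section~\ref{ss:angles},
  $$ \E\kappa=p\quad\text{and}\quad\E(\kappa\zeta)>\sqrt{ab}. $$
\end{itemize}
\end{proposition}

\begin{proof}
Let $k(x,y):=h((xy)^{-1})$, and write
$$ Kg(x):=\int k(x,y)g(y)\,d\mu(y),\qquad
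   K^*f(y):=\int k(x,y)f(x)\,d\mu(x). $$
These functions are smooth. Right translation of $Kg$ corresponds to left
translation of $g$, and vice versa for $K^*f$; namely,
\begin{equation}\label{e:shift}
\begin{aligned}
  Kg(xt)&=\int k(x,y)g(t^{-1}y)\,d\mu(y),\\
  K^*f(ty)&=\int k(x,y)f(xt^{-1})\,d\mu(x).
\end{aligned}
\end{equation}

Let $\Phi(s):=s\log s+(1-s)\log(1-s)$. This is a strictly convex function from
$[0,1]$ to $[-1,0]$. Choose $\eps>0$ so that the given violating pair has
$\Lam-Z_\tau<-4\eps$, and consider the functional
$$ J(f,g):=\Lam(f,g,h)+\eps\int\Phi(f)+\eps\int\Phi(g)
                            -Z_\tau(\alp,\bet)-\eps(\alp^2+\bet^2) $$
on the set of all $H$-invariant pairs with the means $\alp,\bet\le\tau$. This
set is weakly compact in $L^2(G)\times L^2(G)$. Since $K$ is a compact
operator and $\Phi$ is convex, $J$ is weakly lower semicontinuous on it. Let
$(f,g)$ be a minimizer. Then $J(f,g)<-4\eps$, and therefore $(f,g)$ violates
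$Z$. In particular, Lemma~\ref{l:inner} applies to it.

\begin{claim}\label{m:EL}
The functions $f$ and $g$ are smooth, take values in $(0,1)$, and satisfy
$$ \eps\Phi''(f)\nabla f=K\nabla g,\qquad\eps\Phi''(g)\nabla g=K^*\nabla f. $$
\end{claim}

\begin{proof}
Choose $c\in\R$ so that the function $f_1:=(1+e^{(Kg-c)/\eps})^{-1}$ has mean
$\alp$. At each point, $f_1$ is the unique minimizer of
$s\mapsto(Kg-c)s+\eps\Phi(s)$. By~\eqref{e:shift}, the pair $(f_1,g)$ is
$H$-invariant. The minimality of $J(f,g)$ now forces $f=f_1$ almost
everywhere, and we identify these functions. Thus, $f$ is smooth with values
in $(0,1)$, and $\eps\Phi'(f)=c-Kg$. In the same way, $g$ is smooth with
values in $(0,1)$, and $\eps\Phi'(g)=c'-K^*f$ with a constant $c'$. It remains
to differentiate these two equalities using~\eqref{e:shift}.
\end{proof}

By the claim, each of the two gradients takes values in the span of the values
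of the other. Since $f$ is nonconstant and $G$ is connected, this proves i).
The subspace $\fm$ is $\Ad(H)$-invariant by~\eqref{e:equiv}.

Now fix an $\Ad(H)$-invariant inner product on $\fm$, and let
$$ \phi:=\frac{|\nabla f|}{\int|\nabla f|},\qquad
   \chi:=\frac{|\nabla g|}{\int|\nabla g|},\qquad
   \rho:=\frac{\int|\nabla g|}{\int|\nabla f|}. $$
The pair $(\phi,\chi)$ is $H$-invariant by~\eqref{e:equiv}. Write
$p':=\E k=\int\phi\,K\chi$ and $s:=\E(k\zeta)$.

\begin{claim}\label{m:second}
We have $s>\sqrt{ab}+|p'-p|$.
\end{claim}

\begin{proof}
Take the inner products of the two equalities of Claim~\ref{m:EL} with
$\nabla f$ and $\nabla g$, respectively, and integrate. In both cases the
right-hand side becomes $s\int|\nabla f|\int|\nabla g|$. Therefore
$$ \eps\int\Phi''(f)\phi^2=s\rho,\qquad\eps\int\Phi''(g)\chi^2=s/\rho. $$

For real $u,v$ and small $|t|$, the pair $(f+tu\phi,\,g+tv\chi)$ is in the
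domain of $J$, and its means are $\alp+tu$ and $\bet+tv$. The value of $J$ at
this pair is differentiable in $t$ and has a minimum at $t=0$. Hence, the
linear term of its expansion vanishes. For $(u,v)$ as in the definition of a
jet, considering the quadratic term we obtain
$$ s\rho u^2+2p'uv+(s/\rho)v^2\ge(a+2\eps)u^2+2puv+(b+2\eps)v^2. $$
By continuity, this holds for all real $u$ and $v$. Consequently, the numbers
$a_1:=s\rho-a-2\eps$ and $b_1:=s/\rho-b-2\eps$ are nonnegative, and
$a_1b_1\ge(p'-p)^2$. By the Cauchy--Schwarz inequality,
\begin{align*}
  s&=\sqrt{(a+2\eps+a_1)(b+2\eps+b_1)}\\
   &\ge\sqrt{(a+2\eps)(b+2\eps)}+\sqrt{a_1b_1}>\sqrt{ab}+|p'-p|.\qedhere
\end{align*}
\end{proof}

To complete the proof, let $\kappa$ be the convex combination of $k$ and one
of the constants $0$ and $1$ which has $\E\kappa=p$. The difference $\kappa-k$
does not change sign, whence $\E|\kappa-k|=|p'-p|$. Since $|\zeta|\le1$,
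Claim~\ref{m:second} gives $\E(\kappa\zeta)\ge s-|p'-p|>\sqrt{ab}$.
\end{proof}

\section{The case where the gradients span a plane}\label{s:plane}

Semisimplicity enters the argument through the following standard fact.

\begin{lemma}\label{l:lie}
Let $H<G$ be a proper, closed, connected subgroup with the Lie algebra $\fh$.
Then $\dim\fh^\perp\ge2$. In the case of equality, the adjoint action maps $H$
onto the group of all rotations of $\fh^\perp$.
\end{lemma}

\begin{proof}
The image of $H$ is a connected subgroup of $\SO(\fh^\perp)$. If the assertion
fails, then $\dim\fh^\perp\le2$ and this image is trivial. Consequently,
$[\fh,\fh^\perp]=0$, and $\fh$ is an ideal of codimension $1$ or $2$. A
semisimple Lie algebra has no such ideals.
\end{proof}

\begin{proposition}\label{p:plane}
If $H<G$ is a closed connected subgroup of codimension $2$, then no
$H$-invariant pair violates $W$.
\end{proposition}

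\begin{proof}
By Lemma~\ref{l:WV}, a pair violating $W$ also violates $V$. Assuming that
such a pair exists, we apply Proposition~\ref{p:min} to the barrier $V$, with
the inner product inherited from $\fg$. By Lemma~\ref{l:V}, we obtain a smooth
$H$-invariant pair $(f,g)$ and a function $\kappa\colon G\times G\to[0,1]$
such that $\E(\kappa\zeta)>\pi^{-1}\sin\pi p$, where $p=\E\kappa$.

Both gradients take values in the plane $\fh^\perp$. For $t\in H$, the
substitution $(x,y)\mapsto(xt,y)$ preserves the probability measure of
Section~\ref{ss:angles}. It leaves $\nabla g$ unchanged and,
by~\eqref{e:equiv}, rotates $\nabla f$ by $\Ad(t)^{-1}$. By Lemma~\ref{l:lie},
the angle between the gradients is therefore uniformly distributed. Letting
$c:=\cos\pi p$, we conclude that
$$ \E(\kappa\zeta)=\E(\kappa(\zeta-c))+pc
   \le\frac1\pi\int_0^{\pi p}(\cos\theta-c)\,d\theta+pc
   =\frac{\sin\pi p}\pi, $$
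a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{t:aux}}\label{s:final}

We first reduce the theorem to the setting of Section~\ref{s:min}. By the
Peter--Weyl theorem, every neighborhood of the identity contains a closed
normal subgroup $N$ such that $G/N$ is a Lie group. This quotient is compact,
connected, and semisimple. Convolving $h$ with a smooth approximate identity
lifted from a quotient of this sort, we change $h$ arbitrarily little in
$L^1(G)$, keeping its mean and keeping its values in $[0,1]$. The resulting
change in $\Lam(f,g,h)$ is also arbitrarily small. Once $h$ is constant on the
cosets of $N$, averaging $f$ and $g$ over these cosets does not affect
$\Lam(f,g,h)$. Thus, we can assume that $G$ is a Lie group and $h$ is smooth.

Suppose that some pair violates $W$. We apply Proposition~\ref{p:min} with the
trivial subgroup to get a smooth violating pair $(f,g)$, a jet $(a,p,b)$, and
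a subspace $\fm$ of dimension $d\ge1$. Let $H$ be the identity component of
the closed subgroup
$$ \{t\in G\colon f(xt)=f(x)\ \text{and}\ g(tx)=g(x)\ \text{for all}\ x\in G\}. $$
The Lie algebra of $H$ is $\fm^\perp$. By Lemma~\ref{l:lie} we have $d\ne1$,
and by Proposition~\ref{p:plane} we have $d\ne2$. Hence, $d\ge3$.

Since Proposition~\ref{p:min} was applied with the trivial subgroup, we are
free to choose any inner product on $\fm$. The values of $\nabla f$ span
$\fm$, so that $T\mapsto\int|T\nabla f|$ is a norm on the space of linear
operators on $\fm$. Let $T$ minimize this norm subject to $\det T=1$, and from
now on endow $\fm$ with the inner product $\langle T\,\cdot,T\,\cdot\rangle$.
For every traceless operator $S$, the integral $\int|e^{tS}\nabla f|$ is
minimized at $t=0$. Differentiating, we get $\E\langle Sn,n\rangle=0$, where
$n:=\nabla f(x)/|\nabla f(x)|$. Thus, the operator $\E(n\otimes n)$ is scalar,
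and its trace is $1$. In other words, $\E\langle n,e\rangle^2=1/d$ for every
unit vector $e\in\fm$. By the independence of $x$ and $y$, it follows that
$$ \E\zeta^2=\frac1d\le\frac13. $$

Let $\kappa$ be the function given by Proposition~\ref{p:min}~ii) for this
inner product. Its values lie in $[0,1]$ and its mean is $p$; hence, its
variance is at most $p(1-p)$. Recalling that $\E\zeta=0$, and using the
Cauchy--Schwarz inequality, we obtain
$$ \sqrt{ab}<\E(\kappa\zeta)=\E((\kappa-p)\zeta)\le\sqrt{\frac{p(1-p)}3}. $$
This contradicts Lemma~\ref{l:W}. Theorem~\ref{t:aux} is proved, and with it
Theorems~\ref{t:triple} and~\ref{t:main}. \qed

\end{document}
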